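\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}
\newcommand{\V}{\mathbf V}\newcommand{\HH}{\mathbf H}\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\fI}{\mathfrak I}
\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\red}{red}
\newcommand{\ord}{\mathrm{ord}}
\newtheorem{theorem}{Theorem}[subsection]
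\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title[Integral $\Lambda$-adic Eichler--Shimura theory]{Integral $\Lambda$-adic Eichler--Shimura theory for Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $d$ and $p$ an odd prime that splits completely in $F$. We construct a spectral sequence which computes Hida's ordinary \'etale cohomology of the Hilbert modular tower from the $2^d$ higher Hida theories for coherent cohomology. It exists modulo every power of $p$ and requires no hypothesis on Galois representations. At a non-Eisenstein maximal ideal it degenerates and identifies every graded piece of the $\Lambda$-adic \'etale cohomology with a higher Hida module. This extends the integral $\Lambda$-adic Eichler--Shimura isomorphism from modular curves to Hilbert modular varieties of any dimension.
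\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

Hida gave two ways of putting ordinary modular forms into $p$-adic families: one may pass to the limit in the \'etale cohomology of the curves $X_1(Np^r)$ \cite{Hi1}, or one may work with functions on the Igusa tower \cite{Hi2}. Mazur and Wiles \cite{MW} studied the two-step filtration of the first module under a decomposition group at $p$, and Ohta \cite{Oh} identified its graded pieces with the module of $\Lambda$-adic cusp forms and its dual. Wake \cite{Wa} and Cais \cite{C2} gave other proofs. In the formulation of \cite{C2}, the graded pieces become isomorphic over $W(\overline\F_p)$ to the two halves of a $\Lambda$-adic Dieudonn\'e module attached to the Igusa tower. These isomorphisms are integral, which is essential in many applications to Iwasawa theory.

For a Shimura variety of higher dimension the filtration has more steps, and these should correspond to coherent cohomology in all degrees. The ordinary families in question are supplied by the higher Hida theory of Boxer and Pilloni \cite{BP1,BP2} and, for Hilbert modular varieties at a totally split prime, of Grossi \cite{Gr}. The problem is to identify them with the graded pieces of Hida's \'etale cohomology.

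The results we know in dimension greater than one invert $p$ and are local on weight space. Diao, Rosso and Wu \cite{DRW}, extending \cite{AIS} and \cite{RC}, decompose the overconvergent cohomology of $\mathrm{GSp}_4$ near a sufficiently nice classical point. For real quadratic fields, Grossi, Loeffler and Zerbes \cite{GLZ} use an Euler system to compare one graded piece of a Hida family with a higher Hida module, over the field of meromorphic functions on a small disc. They also mention work in progress of Birkbeck and Williams on Hilbert families. Caraiani, Newton and Rodr\'iguez Camargo have lectured on work in progress for ordinary Siegel modular forms. We have not seen either of these last two works.

\subsection{Results}\label{results}

In this paper we solve the problem integrally for Hilbert modular varieties at a totally split prime. Fix a totally real field $F$ of degree $d\ge2$, an odd prime $p$ that splits completely in $F$, and a sufficiently small tame level $K^p$ (see \S\ref{igusa}). Let $\Sigma$ be the set of primes above $p$. \emph{The letter $J$ will denote a subset of $\Sigma$, and $I$ its complement.}

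Let $T$ be the diagonal torus of $\GL_2(F\otimes\Q_p)=\GL_2(\Q_p)^\Sigma$, let $T_0$ be its maximal compact subgroup, and let $T_r$ be the kernel of reduction modulo $p^r$. Write $\Gamma_r$ for the image of $T_r$ modulo the closure of the central subgroup $E:=\cO_F^\times\cap K^p$, and put $\Lambda:=\Z_p[\![\Gamma_1]\!]$. Let $\HH$ be the spherical Hecke algebra over $\Z_p$ away from $p$ and the level. Denote by $Y_r$ the Hilbert modular variety whose level at $p$ consists of the matrices that are upper triangular unipotent modulo $p^r$. With $e$ the idempotent attached to $U_p$, we set
\[
H^i(r,n):=eH^i_c(Y_{r,\overline\Q_p},\Z/p^n)\qquad(r\ge n\ge1).
\]

On the coherent side, let $S$ be the special fiber of the minimal compactification of level $K^p$, and $D_\tau\subset S$ the divisor of the partial Hasse invariant at $\tau\in\Sigma$. Consider the sheaf of cuspidal functions modulo $p^n$ on the $r$-th Igusa cover of the ordinary locus. Take its cohomology in degree $j$, with compact support toward $D_\tau$ for $\tau\in J$ and with arbitrary poles along $D_\tau$ for $\tau\in I$. The \emph{higher Hida module} $M^j_J(r,n)$ is the part on which the partial Frobenius lifts at $J$ and the partial $U_p$-operators at $I$ are invertible (Definition \ref{hhdef}). This is the construction of \cite{BP1,Gr}. It yields a finite group with actions of $\HH$ and $T$, and $\Phi:=\diag(p^{-1},1)\in T$ plays the role of Frobenius.

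Put $W:=W(\overline\F_p)$, with Frobenius $\sigma$, and let $\chi$ be the cyclotomic character of $G_{\Q_p}$. For a finite $\Z_p[T]$-module $M$ we define
\[
\V(M):=(M\otimes W)^{\Phi\otimes\sigma=1},\qquad g\in G_{\Q_p}\text{ acting as }\diag(\chi(g)^{-1},1)\otimes g.
\]
By Lang's theorem, $\V(M)\otimes W=M\otimes W$. Let $w_J$ be the Weyl element that interchanges the two basis vectors at the primes in $J$. For $t=\diag(a,b)\in T$, let $\delta_I(t)\in\Z_p^\times$ be the unit part of $\prod_{\tau\in I}b_\tau/a_\tau$. Our main result is the following (see \S\ref{comparison}).

\begin{theorem}\label{A}
For $r\ge n\ge1$ there is a canonical spectral sequence
\[
E_2^{j,i}=\bigoplus_{|J|=d-i}\V\bigl(M^j_J(r,n)\bigr)\ \Longrightarrow\ H^{i+j}(r,n).
\]
It is equivariant for $\HH$, $G_{\Q_p}$ and $T$, where $t\in T$ acts on the summand indexed by $J$ as $\delta_I(t)\cdot w_Jtw_J$. It is compatible with reduction in $n$ and trace in $r$, and so passes to the $\Lambda$-adic limit.
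\end{theorem}

Torsion and Eisenstein classes are included in this statement. Call a maximal ideal $\m$ of $\HH$ \emph{non-Eisenstein} if it does not occur in the cohomology of the structure sheaf of the toroidal boundary of the first Igusa cover modulo $p$. As is well known, this holds when $\m$ is attached to an absolutely irreducible Galois representation. For such $\m$ put
\[
H_\m:=\varprojlim_{r,n}H^d(r,n)_\m,\qquad M_{J,\m}:=\varprojlim_{r,n}M_J^{|J|}(r,n)_\m,
\]
and let $\Lambda$ act on $M_{J,\m}$ by the rule in Theorem \ref{A}. We obtain the $\Lambda$-adic Eichler--Shimura isomorphism (see \S\ref{free}).

\begin{theorem}\label{B}
Let $\m$ be non-Eisenstein. Then $H^i(r,n)_\m=0$ for $i\neq d$. There are canonical $\HH$-, $T$- and $G_{\Q_p}$-stable submodules $\Fil^J\subset H_\m$, decreasing in $J$ and with $\Fil^\emptyset=H_\m$, having the following property. For every $J$, the $\Lambda$-modules $M_{J,\m}$ and $\gr^J:=\Fil^J/\sum_{J'\supsetneq J}\Fil^{J'}$ are finite and free, and there is a canonical $\HH$-equivariant isomorphism
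\[
\gr^J\otimes_\Lambda W[\![\Gamma_1]\!]\ \simeq\ M_{J,\m}\otimes_\Lambda W[\![\Gamma_1]\!].
\]
It carries $1\otimes\sigma$ to $\Phi\otimes\sigma$, and $g\otimes g$ to $\diag(\chi(g)^{-1},1)\otimes g$ for $g\in G_{\Q_p}$.
\end{theorem}

\begin{remark}
Freeness on each side separately is known under similar hypotheses \cite{Sh,Gr}; what is new is the comparison. We do not prove that its specializations at classical weights agree with the comparison isomorphisms of Faltings. In particular we do not settle the conjecture of \cite{GLZ} that their meromorphic isomorphism has no bad specializations.
\end{remark}

\subsection{Overview of the article}

Section \ref{prelim} collects facts about Igusa varieties and proves the cohomological lemmas that we need. In \S\ref{bruhat} we cut the Hilbert modular variety of infinite level into $2^d$ Bruhat strata $\cY_J$, as in \cite{CGH}. Following Emerton \cite{Em}, we treat the ordinary part as the homology of the unipotent group $N=N_J\times N_I$.

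The two factors are handled differently. In \S\S\ref{open}--\ref{other} we use Scholze's anticanonical tower \cite{Sc2} to show that $\cY_J/N_J$ is a subspace of the analytified perfect Igusa variety in characteristic $p$. This produces the partial support condition. The group $N_I$ then acts through the unipotent action of Caraiani--Scholze \cite{CS} and Howe \cite{Ho1}. Howe observed that the coinvariants of this action are Hida's ordinary forms \cite{Ho1,Ho2}. With coefficients in $W_n(\cO^\flat)/W_n(\cO^{\flat\circ\circ})$, we show that these coinvariants account for all of the $N_I$-homology. In \S\S\ref{hida}--\ref{comparison} we identify the result with $M_J$ and return to constant coefficients by Artin--Schreier--Witt theory. Theorem \ref{B} is deduced in \S\ref{free} by reducing freeness and control to characteristic $p$, as in \cite[\S3.1]{C1} and \cite{C2}.

\subsection{Notation}

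Put $C:=\mathbf C_p$ and normalize valuations by $v(p)=v(p^\flat)=1$. Fix a compatible system $\eps\in C^\flat$ of primitive $p$-power roots of unity, and an ordering of $\Sigma$. The Frobenius of any ring of Witt vectors is written $\sigma$. Unadorned tensor products are over $\Z_p$. Groups act on spaces on the right and on cohomology on the left. Conditions on a point of an analytic space refer to its rank one generization. We write $N\simeq\Q_p^\Sigma$ for the upper unipotent group, $N_J\simeq\Q_p^J$ for its factor at $J$, and $N(k)$, $N_J(k)$ for the subgroups with entries in $p^{-k}\Z_p$. The integer $n$ is usually omitted from the notation.

\section{Igusa varieties and their cohomology}\label{prelim}

\subsection{Hilbert modular varieties and Igusa towers}\label{igusa}

We assume that $K^p$ is neat, that $E\subset1+p\cO_F$, and that $\det(K^p)\cap\cO_{F,+}^\times=E^2$. This can be arranged by shrinking $K^p$, using Chevalley's theorem on units \cite[Lemma 2.5]{TX}. The Hilbert modular scheme $Y/\Z_p$ of level $K^p$ is the quotient of a fine moduli scheme of polarized abelian schemes with real multiplication by the action of units on polarizations. Since $p$ is odd, $E^2\cap(1+p^r\cO_F)=(E\cap(1+p^r\cO_F))^2$. Hence, also at level $p^r$, a unit that stabilizes a geometric component acts trivially on it. Our varieties are thus, geometrically, unions of components of fine moduli spaces. We work freely with the universal abelian scheme $A$, taking level structures at $p$ modulo the closure of $E$.

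We use the following standard facts; see \cite{TX,Gr} and \cite[Chapter 4]{Hi2}. The $\F_p$-scheme $S$ is normal and projective. The $D_\tau$ are Cartier divisors that avoid the cusps. We write $h_\tau$ for a local equation of $D_\tau$, and set $h_J=\prod_Jh_\tau$, $D_J=\sum_JD_\tau$ and $\Ha=h_\Sigma$. Put
\[
S_J:=S\smallsetminus D_I,\qquad S^\circ:=S_\emptyset\smallsetminus\{\text{cusps}\}.
\]
For each $K\subset\Sigma$, the stratum of $S$ on which exactly the $h_\tau$ with $\tau\in K$ vanish is affine \cite{GK}. Dividing $A$ by the $\tau$-part of the kernel of Frobenius defines a finite homeomorphism $\Fr_\tau:S\to S$. These maps commute, and their product is the Frobenius. One has $\Fr_\tau^*D_\tau=pD_\tau$ and $\Fr_\tau^*D_{\tau'}=D_{\tau'}$ for $\tau'\neq\tau$.

Over the formal completion of $Y$ along $S^\circ$, let $\fI_r$ be the \'etale $\Gamma_0/\Gamma_r$-cover that trivializes the multiplicative and \'etale parts of $A[p^r]$. Let $\Ig_r$ be its special fiber. The cover extends to an \'etale cover of the ordinary locus of a toroidal compactification. Its partial minimal compactification $\fI_r^*$ has normal special fiber, and its cusps are finite \'etale over $\Z_p$. The ideal of the toroidal boundary pushes forward to the ideal of the cusps and has no higher direct images \cite{AIP}.

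Let $\wt\fI$ be the formal scheme over $\varprojlim\fI_r$ that classifies $\cO_F$-linear isomorphisms
\[
\beta:(\mu_{p^\infty}\times\Q_p/\Z_p)^\Sigma\simeq A[p^\infty].
\]
By \cite[\S4.3]{CS} (see also \cite{Ho1}), its special fiber is the perfection of $\varprojlim\Ig_r$, it is the Witt vector lift of this special fiber, and the quasi-isogenies of the source of $\beta$ act on it. In particular $T$ acts. The element $\varphi_\tau:=\diag(p^{-1},1)_\tau$ divides $A$ by its canonical subgroup at $\tau$. It acts on each $\fI_r^*$, preserves the cusps, and lifts $\Fr_\tau$. The product $\Phi$ of the $\varphi_\tau$ is the Witt vector Frobenius of $\wt\fI$.

For each $\tau$, the unipotent quasi-isogenies form the group $\Hom(\Q_p,\mu_{p^\infty})$. This is the union over $k\in\Z$ of the diagonalizable groups $\Hom(\Q_p/p^k\Z_p,\mu_{p^\infty})$, and it acts trivially on the underlying topological space. So $\cO_{\wt\fI}/p^n$ carries $d$ commuting structures of the following kind.

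\begin{definition}
A \emph{ball grading} on a $\Z/p^n$-module $P$ is a family of gradings by the groups $\Q_p/p^k\Z_p$, $k\in\Z$, each refining the previous one. A compact open set $B\subset\Q_p$ then determines a direct summand $P_B$. The \emph{stalk at zero} is $P_{(0)}:=\varinjlim_kP_{p^k\Z_p}$, the limit being taken along the projections.
\end{definition}

The map $\wt\fI\to\varprojlim\fI_r$ classifies splittings of the connected-\'etale sequence, so it is a torsor under $\Hom(\Q_p/\Z_p,\mu_{p^\infty})^\Sigma$. The functions on $\varprojlim\fI_r$ are therefore those of degree in $\Z_p^\Sigma$. The element $\diag(a,b)$ multiplies degrees by $b/a$. Thus $\varphi_\tau$ multiplies the degree at $\tau$ by $p$, and the normalized trace of $\varphi_\tau$, which is the usual partial $U_p$-operator, is
\begin{equation}\label{psi}
\psi_\tau=\varphi_\tau^{-1}\circ(\text{projection onto degree in $p\Z_p$ at $\tau$}).
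\end{equation}

\subsection{Unipotent homology}

Our coefficient module will be
\[
Q:=W_n(C^\flat)/W_n(\m_{C^\flat}).
\]
It is free over $\Z/p^n$ and is a discrete $W(\cO_{C^\flat})$-module. If $P$ is ball graded, a continuous function $g:\Q_p\to W(\cO_{C^\flat})$ acts on $P\otimes Q$ by $f\otimes q\mapsto\sum_af_a\otimes g(a)q$. Here $f=\sum f_a$ is the decomposition for any sufficiently fine grading. We let $x\in\Q_p$ act by
\begin{equation}\label{action}
x\cdot(f\otimes q)=\sum_af_a\otimes[\eps^{ax}]q.
\end{equation}

\begin{lemma}\label{fourier}
Let $P$ be ball graded.
\begin{enumerate}
\item If $P'\subset P$ is a submodule and $P'\otimes Q$ is stable under $\Q_p$, then $P'$ is a ball graded submodule.
\item The limit $\varinjlim_kH^i(p^{-k}\Z_p,P\otimes Q)$ along corestriction vanishes for $i\ne1$, and is naturally $P_{(0)}\otimes Q$ for $i=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
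Put $\mu_m:=[\eps^{p^{-m}}]-1$. It is a unit of $W_n(C^\flat)$, so it acts surjectively on $Q$, with kernel $Q[\mu_m]=\mu_m^{-1}W_n(\m_{C^\flat})/W_n(\m_{C^\flat})$.

(1) Take $f\in P'$ and decompose it for the grading by $\Q_p/p^k\Z_p$, choosing representatives $a\in\Z[1/p]$. As $\Z/p^n$ is self-injective, it suffices to show that $\ell(f_a)=0$ for every linear form $\ell:P/P'\to\Z/p^n$. By hypothesis, $\sum\ell(f_a)[\eps^a]$ kills $Q[\mu_{-k}]$. Suppose that $\ell(f_a)=p^ic_a$ with $i<n$ and some $c_a$ a unit. Testing on $p^{n-1-i}Q[\mu_{-k}]$ shows that $\sum\bar c_a\eps^a$ multiplies $\m_{C^\flat}$ into $(\eps^{p^k}-1)\m_{C^\flat}$. It is therefore divisible by $\eps^{p^k}-1$. But
\[
\F_p[\Z[1/p]/p^k\Z]\longrightarrow\cO_{C^\flat}/(\eps^{p^k}-1)
\]
is injective, since $\cO_{C^\flat}$ is faithfully flat over each $\F_p[\![\eps^{p^{-m}}-1]\!]$. This is a contradiction.

(2) There is an exact sequence
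\[
0\to\bigoplus_{j\in\Z}P_{p^j\Z_p^\times}\to P\to P_{(0)}\to0,
\]
and $\Q_p$ acts trivially on $P_{(0)}\otimes Q$. For a trivial module, corestriction is multiplication by $p$ on $H^0$. It is the identity on $H^1$ if we evaluate homomorphisms at $p^{-k}$. So it remains to prove vanishing when $P=P_{p^j\Z_p^\times}$.

On $p^j\Z_p^\times$, the function $[\eps^{ap^{-k}}]-1$ is $\mu_{k-j}$ times a continuous function with unit values. Hence $H^1=0$ and $H^0=P\otimes Q[\mu_{k-j}]$. Corestriction from $k$ to $l$ is, up to an automorphism, multiplication by $\mu_{k-j}/\mu_{l-j}$. It sends $z/\mu_{k-j}$ to $z/\mu_{l-j}$ for $z\in W_n(\m_{C^\flat})$. Choose $0\ne\varpi\in\m_{C^\flat}$ with $\mu_0^{-1}\in[\varpi]^{-1}W_n(\cO_{C^\flat})$. Then $\mu_m^{-1}\in[\varpi]^{-p^{-m}}W_n(\cO_{C^\flat})$, so $z/\mu_m$ is zero in $Q$ for $m\gg0$.
\end{proof}

\subsection{Cohomology with compact supports}

We take cohomology on locally spatial diamonds that are partially proper over $C$, or equivalently over $C^\flat$. We use only formal properties of $H_c$, which hold for all torsion coefficients \cite{Be,Sc3}: excision, Mayer--Vietoris for finite covers by closed generizing subsets, continuity along profinite \'etale towers, and the Hochschild--Serre spectral sequence. For a variety over $C$, these groups agree with the algebraic ones \cite[\S7.1]{Be}.

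On a perfectoid space over $C^\flat$, let $\cQ$ be the \'etale sheaf $W_n(\cO)/W_n(\cO^{\circ\circ})$. Its stalk at a geometric point with field $C'$ is $W_n(C')/W_n(\m_{C'})$. Its formation therefore commutes with pro-\'etale pullback, including restriction to Zariski closed subspaces, and it descends to quotients by free actions of profinite groups. Since $\sigma-1$ is bijective on $W_n(\cO^{\circ\circ})$, Artin--Schreier--Witt theory gives an exact sequence
\begin{equation}\label{AS}
0\to\Z/p^n\to\cQ\xrightarrow{\sigma-1}\cQ\to0.
\end{equation}
On an affinoid perfectoid space with ring $B$, the higher cohomology of $\cO^+$ is almost zero \cite[Proposition 7.13]{Sc1}. So that of $\cO^{\circ\circ}=\m_{C^\flat}\otimes_{\cO_{C^\flat}}\cO^+$ is zero. Thus $\cQ$ is acyclic there, with sections $W_n(B)/W_n(B^{\circ\circ})$.

Let $\cZ_r$ be the perfection of the analytification of the \emph{scheme} $\Ig_r\times_{\F_p}C^\flat$, and put $\cZ:=\varprojlim\cZ_r$. The group $T$ acts on $\cZ$. As $S$ is proper, there is a specialization map $\spe:\cZ_r\to S$. For $V\subset S$ open, let $\cZ_r(V)$ and $\cZ(V)$ be the preimages of $V$; they are closed and generizing.

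For $V$ affine, let $R_r(V)$ be the perfection of the coordinate ring of the normalization of $V$ in $\Ig_r$. Let $\mathfrak a_r(V)\subset R_r(V)$ be the radical ideal of the preimage of $V\smallsetminus S^\circ$. We define sheaves on $S$ by
\[
\cA_r(V):=W_n(\mathfrak a_r(V)),\qquad\cA:=\varinjlim_r\cA_r.
\]
They are flat over $\Z/p^n$ and $T$-equivariant, and $\cA|_{S^\circ}=\cO_{\wt\fI}/p^n$.

\begin{lemma}\label{local}
Let $V\subset S$ be affine and open.
\begin{enumerate}
\item The group $H^i_c(\cZ_r(V),\cQ)$ is $\cA_r(V)\otimes Q$ for $i=0$, and vanishes for $i>0$.
\item The $\Z/p^n[\Gamma_1/\Gamma_r]$-module $\cA_r(V)$ is free, with $\Gamma_s$-invariants $\cA_s(V)$ for $1\le s\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $R=R_r(V)$ and $\mathfrak a=\mathfrak a_r(V)$. The space $\cZ_r(V)$ is the complement of the zero locus of $\mathfrak a$ in the proper affinoid perfectoid space $\operatorname{Spa}(B,\cO_{C^\flat}+B^{\circ\circ})$, where $B=R\,\widehat\otimes\,C^\flat$. An $\F_p$-basis of $R$ is an orthonormal basis of $B$ for the spectral norm. So the map $W_n(R)\otimes Q\to W_n(B)/W_n(B^{\circ\circ})$ is bijective for $n=1$, and hence for all $n$. The same applies to $R/\mathfrak a$, and excision gives (1).

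By (1) and Hochschild--Serre, $H^i(\Gamma_s/\Gamma_r,\cA_r(V))\otimes Q=H^i_c(\cZ_s(V),\cQ)$. This gives the invariants and shows that $H^1$ vanishes. An $\F_p$-representation of a finite $p$-group with vanishing $H^1$ is free. This proves (2) for $n=1$, and the general case follows from flatness over $\Z/p^n$.
\end{proof}

The tilt of the generic fiber $\wt\fI_C$ of $\wt\fI_{\cO_C}$ is an open subspace of $\cZ(S^\circ)$ with the same rank one points. By means of $\eps$ we identify $N$ with a group of unipotent quasi-isogenies over $\cO_C$, so that $N$ acts on $\wt\fI_C$.

\begin{lemma}\label{tiltaction}
For affine $V\subset S^\circ$, the resulting action of each factor of $N$ on $\cA(V)\otimes Q$ is given by \eqref{action}.
\end{lemma}

\begin{proof}
Put $R=\varinjlim R_r(V)$. The element $x$ acts on $W(R)\,\widehat\otimes\,\cO_C$ through the character $a\mapsto(\eps^{ax})^\sharp$ of the grading. The character $a\mapsto[\eps^{ax}]$ likewise defines a continuous ring automorphism of $W(R\,\widehat\otimes\,\cO_{C^\flat})$, which lifts the first one along Fontaine's map $\theta$. It is therefore the Witt vector lift of the tilt of $x$.
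\end{proof}

\section{The ordinary cohomology of the Bruhat strata}

\subsection{The Bruhat stratification}\label{bruhat}

Let $\cY$ be the limit, as a diamond, of the analytic Hilbert modular varieties over $C$ of tame level $K^p$ and all levels at $p$. A geometric point $y$ gives an abelian variety $A_y$ and a basis $e_1,e_2$ of $T_pA_y$ over $\Z_p^\Sigma$. The group $\GL_2(\Q_p)^\Sigma$ acts by changing the basis, and changing $A_y$ by the corresponding quasi-isogeny. Write $\red(y)\in S$ for the reduction of the moduli point of $A_y$. Taking Tate modules defines a $TN$-equivariant map $\iota:\wt\fI_C\to\cY$.

Call $y$ \emph{ordinary at $\tau$} if $\red(y)\notin D_\tau$. This includes all points of bad reduction, where the reduction is a torus. The Hodge--Tate filtration gives continuous equivariant maps $\pi_\tau:|\cY|\to|\mathbf P^1|$. The line $\pi_\tau(y)$ is $\Q_p$-rational exactly when $y$ is ordinary at $\tau$, and it is then spanned by the Tate module of the multiplicative part \cite[\S III.3]{Sc2}. Define
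\[
\cY_J:=\{y:\ \pi_\tau(y)=\langle e_1\rangle\text{ if and only if }\tau\in I\}.
\]
These strata are $TN$-stable, and $\bigcup_{J'\supset J}\cY_{J'}$ is open. For a locally closed union of strata $\mathcal X$, put
\[
H^i_\ord(\mathcal X):=\varinjlim_kH^i_c(\mathcal X/\Gamma_rN(k),\Z/p^n),
\]
with the limit taken along trace maps. The group $T$ acts on this limit, and the trace for $\Gamma_r/\Gamma_{r+1}$ gives transition maps in $r$.

Conjugation by powers of $\diag(p,1)$ identifies $H^i_\ord(\cY)$ with the localization of $H^i_c(\cY/\Gamma_rN(0),\Z/p^n)$ at $U_p$. The space $\cY/\Gamma_rN(0)$ is the limit over $s\ge r$ of the covers of $Y_r$ given by a $\Gamma_0(p^s)$-structure. The operator $U_p$ at level $s+1$ factors through level $s$, as in \cite{Hi1}. Therefore
\begin{equation}\label{hidaord}
H^i_\ord(\cY)=H^i(r,n).
\end{equation}
This identification defines the $T$-action and the transition maps used in \S\ref{results}. The element $\diag(p,1)_\tau$ acts as the Hecke operator $U_\tau$.

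\subsection{The open stratum}\label{open}

Let $\cY^a\subset\cY_\Sigma$ be the open locus where $v(\Ha)<1/4$ and, at each $\tau$, the point $p^{-1}e_1$ lies outside the canonical subgroup. It is stable under $T_0N(0)$, under the center, and under $s_\tau:=\diag(1,p)_\tau$. Put $s:=\prod s_\tau$ and $w:=w_\Sigma$.

\begin{lemma}\label{dynamics}
For every $y\in\cY_\Sigma$ we have $ys^m\in\cY^a$ for $m\gg0$.
\end{lemma}

\begin{proof}
The abelian variety $A_m:=A_{ys^m}$ has Tate module $\langle e_1,p^me_2\rangle$. Fix $\tau$. If $y$ is ordinary at $\tau$, its multiplicative line is spanned by some $e_2+xe_1$. In the basis $e_1,p^me_2$ this line tends to the second axis, as required.

Otherwise we use the theory of Katz and Lubin \cite[\S3.10]{Ka}. In a one-dimensional formal group of height two, the $p+1$ subgroups of order $p$ have positive degrees with sum $1$. At least $p$ of them have the minimal degree, which equals $v(h_\tau)/p$ if it is less than $1/(p+1)$. Let $d_m\in(0,1)$ be the degree of the subgroup generated by $p^{-1}e_1$ in $A_m$ at $\tau$. The quotient by it is the $\tau$-divisible group of $A_{m+1}$. There the kernel of the dual isogeny has degree $1-d_m$ and does not contain $p^{-1}e_1$. According as this kernel has maximal degree or not, we get
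\[
d_{m+1}=d_m/p\qquad\text{or}\qquad d_{m+1}\le1-p(1-d_m).
\]
Hence $d_m\to0$, which proves the lemma.
\end{proof}

\begin{theorem}\label{rho}
There is a morphism $\rho:\cY_\Sigma\to\cZ$, compatible with Hecke correspondences away from $p$, such that:
\begin{enumerate}
\item $\rho$ is an $N$-torsor, and $\rho(yt)=\rho(y)\,wtw$ for $t\in T$;
\item for $y\in\cY^a$ we have $\spe\rho(y)=\red(y)$;
\item for $z\in\wt\fI_C$ we have $\rho(\iota(z)w)=z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first identify $\cY^a/N(0)$ with the locus $v(\Ha)<1/4$ in $\cZ$, following \cite[\S III.2]{Sc2}. We use the following form of the tilting equivalence, which is the argument of \cite[Corollary III.2.19]{Sc2}. Let $(\mathfrak X_m)$ and $(\mathfrak X'_m)$ be towers of flat formal schemes over $\cO_C$ and $\cO_{C^\flat}$. Suppose that the transition maps of the second are relative Frobenius maps, and that the towers are identified over $\cO_C/p^{1/2}=\cO_{C^\flat}/(p^\flat)^{1/2}$. Then the generic fiber of $\varprojlim\mathfrak X_m$ is perfectoid, and its tilt is functorially the perfection of the generic fiber of $\mathfrak X_0'$.

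For $y\in\cY^a$, the natural isogeny $A_{m+1}\to A_m$ is the quotient by the canonical subgroup. Conversely, such a chain of isogenies determines $\langle e_1\rangle=\bigcap T_pA_m$. So $\cY^a/\Gamma_0N(0)$ is the limit of the loci $v(\Ha)<p^{-m}/4$ in $Y_C^{\rm an}$, along division by the canonical subgroup. Let $C_r$ denote the canonical subgroup of level $r$. The cover $\cY^a/\Gamma_rN(0)$ classifies two further data. One is a compatible system of $\cO_F$-generators $p^{-r}e_1$ of the groups $A_m[p^r]/C_r$, for $m\ge r$. The other is the value modulo $p^r$ of the Weil pairing on $e_1,e_2$ relative to $\eps$, which is locally constant. Similarly $\Ig_r$ classifies a generator of $A[p^r]/\ker(\mathrm{Frob}^r)$ together with the value of the pairing. We compare the generators over two open sets.

\emph{The locus of good reduction.} Let $\mathfrak X_m$ be the formal scheme over the $p$-adic completion of $Y_{\cO_C}$ obtained locally by adjoining $u$ with $u\wt\Ha=p^{p^{-m}/4}$, where $\wt\Ha$ lifts $\Ha$. The canonical subgroup is congruent to the kernel of Frobenius modulo $p^{3/4}$, and dividing by it gives maps $\mathfrak X_{m+1}\to\mathfrak X_m$ that lift the relative Frobenius modulo $p^{1/2}$ \cite[Corollary III.2.6 and the proof of Theorem III.2.15]{Sc2}. For $m\ge r$, consider the finite flat group schemes $A[p^r]/C_r$ over $\mathfrak X_m$. By the same congruences, their total spaces form a tower that agrees modulo $p^{1/2}$ with the relative Frobenius tower of $A[p^r]/\ker(\mathrm{Frob}^r)$. Tilting identifies the two limits. By functoriality it respects the $\cO_F$-module structures, and hence the generators.

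\emph{The ordinary locus.} Here we tilt the tower $(\fI^*_{r,\cO_C},\Phi)$ and its closed subtower of cusps, and then remove the cusps.

The two open sets cover, since the cusps are ordinary. On the overlap both identifications come from the same tower, so they glue. Passing to the limit over $r$ gives
\[
\rho:\cY^a/N(0)\ \simeq\ \{v(\Ha)<1/4\}\subset\cZ.
\]
Property (2) follows from the congruence modulo $p^{1/2}$. Property (3) holds because $\wt\fI=\varprojlim_\Phi\varprojlim_r\fI_r$. The vector $e_1$ corresponds to the \'etale part, so $\rho(yt)=\rho(y)wtw$ for $t$ in $T_0$ or in the center. The formula also holds for $t=s_\tau$. Indeed $A_{ys_\tau s^m}\to A_{ys^m}$ is the quotient by the canonical subgroup at $\tau$. This defines a map of towers which reduces to, and hence tilts to, the partial Frobenius $\varphi_\tau=(ws_\tau w)^{-1}$.

By Lemma \ref{dynamics}, the open sets $\cY^as^{-k}$ increase to $\cY_\Sigma$. We extend $\rho$ by setting $\rho(y):=\rho(ys^k)\Phi^k$ for $k\gg0$. This is well defined and $T$-equivariant by the preceding paragraph. Since $s^kN(0)s^{-k}=N(k)$, it induces isomorphisms
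\[
\cY^as^{-k}/N(k)\ \simeq\ \{v(\Ha)<p^k/4\}\subset\cZ.
\]
The right sides exhaust $\cZ$, because $\Ha$ vanishes nowhere on $\Ig_r$. The groups $N(k)$ exhaust $N$. Hence the preimage of the $k$-th open set is $\cY^as^{-k}\times^{N(k)}N$, and $\rho$ is an $N$-torsor.
\end{proof}

\subsection{The other strata}\label{other}

The translate $\cY_Jw_I$ lies in $\cY_\Sigma$, so we may define $\rho_J(y):=\rho(yw_I)$ for $y\in\cY_J$. It satisfies
\begin{equation}\label{twist}
\rho_J(yt)=\rho_J(y)\,w_Jtw_J\qquad(t\in T).
\end{equation}

\begin{proposition}\label{strata}
\leavevmode
\begin{enumerate}
\item The map $\rho_J:\cY_J\to\cZ(S_J)$ is an $N_J$-torsor. In particular $N_I$ acts on $\cZ(S_J)$.
\item This action preserves $\cZ(V)$ for every open $V\subset S_J$.
\item For affine $V\subset S_J$, the ball gradings at $\tau\in I$ extend to $\cA(V)$, and $N_I$ acts on $H^0_c(\cZ(V),\cQ)=\cA(V)\otimes Q$ by \eqref{action}.
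\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Theorem \ref{rho}(1) and (2), $\rho^{-1}\cZ(S_J)$ consists of the points of $\cY_\Sigma$ that are ordinary at every $\tau\in I$. At such a point the multiplicative lines are spanned by $e_2+x_\tau e_1$ for a unique $x\in\Q_p^I$. The function $x$ is continuous, $N_I$ acts on it by translation, and its zero locus is $\cY_Jw_I$. So $\rho^{-1}\cZ(S_J)=\cY_Jw_I\times N_I$, which gives (1).

(2) We must show that $\spe\rho_J(yu)=\spe\rho_J(y)$ for $u\in N_I$. The element $\prod_Js_\tau$ commutes with $u$ and acts on $S$ by a bijection. By Lemma \ref{dynamics} we may therefore assume that $yw_I\in\cY^a$. Then also $yuw_I\in\cY^a$, and it remains to see that $\red(yu)=\red(y)$. The quasi-isogeny between $A_y$ and $A_{yu}$ is supported at ordinary primes. It is an isomorphism on the multiplicative parts and on the \'etale quotients. In the case of good reduction it is therefore an isomorphism on special fibers, where the connected-\'etale sequence splits canonically. In the case of toric reduction it identifies the character groups and the period lattices, with their polarizations and tame level structures. The two points then reduce to the same cusp.

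(3) Choose a dense affine open $V'\subset V\cap S^\circ$, so that $\cA(V)\subset\cA(V')$. The map $z\mapsto\iota(z)w_J$ from $\wt\fI_C$ to $\cY_J$ is $N_I$-equivariant. It is a section of $\rho_J$ by Theorem \ref{rho}(3). By Lemma \ref{tiltaction}, $N_I$ acts on $\cA(V')\otimes Q$ by \eqref{action}. It preserves $\cA(V)\otimes Q$ by (2) and Lemma \ref{local}. Now apply Lemma \ref{fourier}(1).
\end{proof}

Let $\cJ$ be the sheaf on $S_J$ obtained from $\cA$ by taking the stalk at zero in each direction $\tau\in I$. The summands of degree in $p^k\Z_p^I$ are $T_0$-stable, and so are the projections onto them. Hence
\[
\cJ_r:=\cJ^{\Gamma_r}=\varinjlim_k(\cA_r)_{p^k\Z_p^I}.
\]
By Lemma \ref{local}(2), for affine $V\subset S_J$ the module $\cJ_r(V)$ is flat over $\Z/p^n[\Gamma_1/\Gamma_r]$, and $\cJ(V)$ has no higher $\Gamma_r$-cohomology.

\subsection{Higher Hida modules}\label{hida}

Fix $r$ and $n$. Let $\cL\subset\cA_r$ be the subsheaf of sections whose restriction to $S^\circ$ lies in $\cO_{\fI_r}/p^n$, that is, has degree in $\Z_p^\Sigma$. By \eqref{psi} and Proposition \ref{strata}(3), the operator
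\[
U_J:=\prod_{\tau\in J}\varphi_\tau\prod_{\tau\in I}\psi_\tau=\varphi_J\psi_I
\]
and each of its factors act on $\cL|_{S_J}$, covering homeomorphisms of $S_J$.

Any flat lift of $\cO_S$ to $\Z/p^n$ is a finite $W_n\cO_S$-algebra via $(x_i)\mapsto\sum p^i\tilde x_i^{p^{n-i}}$. On $\cO_{\fI_r}/p^n\subset\cA_r|_{S^\circ}$ this is the action through $\sigma^n$. We let $W_n\cO_S$ act on all of $\cA_r$ through $\sigma^n$. Then $\cL$ is a submodule, and we put
\[
\cL(a,b):=[h_J]^a[h_I]^{-b}\cdot\cL\qquad(a,b\ge0).
\]

\begin{proposition}\label{lattice}
\leavevmode
\begin{enumerate}
\item The $W_n\cO_S$-module $\cL$ is coherent. Over the ordinary locus $S_\emptyset$ it is the sheaf of cuspidal functions modulo $p^n$ on $\fI_r^*$.
\item There is a $b_0$ such that, for $a\ge0$ and $b\ge b_0$, the operator $U_J$ preserves $\cL(a,b)$, and the maps
\[
H^j(S,\cL(a,b))\to H^j(S_J,\cL(a,0))\to H^j(S_J,\cL)\to H^j(S_J,\cJ_r)
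\]
become isomorphisms on inverting $U_J$. On the last group $U_J$ is already invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $n=1$, the sheaf $\cL$ is the ideal of the reduced boundary in the normalization of $S$ in $\Ig_r$, so it is coherent. In general, the graded pieces of the filtration $\cL\cap p^i\cA_r$ are quasi-coherent submodules of a Frobenius pushforward of this sheaf. So $\cL$ is coherent.

The cusps of $\fI_r^*$ form a flat $\Phi$-stable subscheme, so cuspidal functions lie in $\cL$. Conversely, by normality a section of $\cL$ over $S_\emptyset$ is locally congruent modulo $p$ to a cuspidal function. We subtract this function, divide by $p$, and conclude by induction on $n$.

(2) The projection formula gives $U_J(\Fr_I^*(x)f)=\Fr_J^*(x)U_J(f)$ for $x\in W_n\cO_S$. As $\cL$ is finite over $\Fr_I^*W_n\cO_S$, and $U_J$ preserves $\cL|_{S_J}$, there is a $c$ with $U_J\cL\subset\cL(0,c)$. It follows that
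\[
U_J\,\cL(a,pb)\subset\cL(pa,b+c).
\]
So $U_J\cL(a,b)\subset\cL(a,b-1)$ for all $b$ beyond some $b_0$. Since $H^j(S_J,\cL(a,0))=\varinjlim_bH^j(S,\cL(a,b))$, this deals with the first map.

A radical ideal $\mathfrak a$ of a perfect ring which is contained in $\sqrt{(h)}$ equals $\bigcup_mh^{1/p^m}\mathfrak a$. Hence each local section $f$ of $\cA_r$ is divisible in $\cA_r$ by the Teichm\"uller lift of some root of $h_J$. For $f\in\cL$ we get $\varphi_J^kf\in\cL(a,0)$ for $k\gg0$. By the projection formula, $\psi_I$ preserves $\cL(a,0)|_{S_J}$. So $U_J$ is locally nilpotent on $\cL/\cL(a,0)$ over $S_J$. Cohomology on $S_J$ commutes with filtered colimits, so this deals with the second map.

Finally, $\varphi_J^{-k}\varphi_I^k\cL$ consists of the sections of $\cA_r$ of degree in $p^{-k}\Z_p^J\times p^k\Z_p^I$. Every section has bounded degree, so $\cJ_r=\varinjlim_k\varphi_J^{-k}\varphi_I^k\cL$ along the projections. When each term is identified with $\cL$, the transition maps become $U_J$, by \eqref{psi}. Thus $\cJ_r=\cL[U_J^{-1}]$.
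\end{proof}

The groups $H^j(S,\cL(a,b))$ are finite. So $U_J$ is locally finite on $H^j(S_J,\cL(a,0))$, and it defines an idempotent $e_J=\lim U_J^{k!}$.

\begin{definition}\label{hhdef}
We set $M^j_J(r,n):=\varprojlim_ae_JH^j(S_J,\cL(a,0))$.
\end{definition}

In \cite{BP1,Gr}, compact supports are defined by choosing a coherent extension across $D_J$ and multiplying it by the powers of an ideal of $D_J$. Any such extension is a coherent $W_n\cO_S$-module, so by Proposition \ref{lattice}(1) it gives the same pro-system as $(\cL(a,0))_a$. By the vanishing recalled in \S\ref{igusa}, one may equally work on a toroidal compactification. Thus Definition \ref{hhdef} is their construction, applied to the cuspidal functions on $\fI_r$.

By Proposition \ref{lattice}(2), the module $M^j_J(r,n)$ is finite and
\begin{equation}\label{MJ}
M^j_J(r,n)=H^j(S_J,\cJ_r).
\end{equation}
The group $T$ acts on the right side. The element $\diag(p,1)_\tau$ acts as $\varphi_\tau^{-1}$ for $\tau\in J$ and as $\psi_\tau$ for $\tau\in I$. In particular $\Phi=\varphi_J\psi_I^{-1}$.

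\subsection{The comparison isomorphism}\label{comparison}

\begin{theorem}\label{main}
For $r\ge n$ there are canonical isomorphisms
\[
H^{j+|I|}_\ord(\cY_J)\ \simeq\ \V\bigl(M^j_J(r,n)\bigr)\qquad(j\in\Z),
\]
with the equivariance and compatibility properties stated in Theorem \ref{A}.
\end{theorem}

\begin{proof}
Put $G_k:=\Gamma_rN_I(k)$. By neatness, $G_kN_J$ acts freely on $\cY_J$. By Proposition \ref{strata}(1), the map
\[
f_l:\cY_J/G_kN_J(l)\to\cZ(S_J)/G_k
\]
is \'etale, and its geometric fibers are torsors under $N_J/N_J(l)$. The stalks of $f_{l!}\Z/p^n$ are the free modules on these fibers. Hence the trace induces an isomorphism $\varinjlim_lf_{l!}\Z/p^n\simeq\Z/p^n$, and
\begin{equation}\label{step1}
H^i_\ord(\cY_J)=\varinjlim_kH^i_c(\cZ(S_J)/G_k,\Z/p^n).
\end{equation}

We first compute the right side with coefficients in $\cQ$. For affine $V\subset S_J$, Lemma \ref{local} and Proposition \ref{strata} give
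\[
H^i_c(\cZ(V)/G_k,\cQ)=H^i(G_k,\cA(V)\otimes Q).
\]
Apply Lemma \ref{fourier}(2) to each $\tau\in I$ in turn. It shows that $\varinjlim_kH^i(N_I(k),\cA(V)\otimes Q)$ is $\cJ(V)\otimes Q$ for $i=|I|$ and is zero otherwise. The action of $T$ is twisted here by its action on $\varinjlim_kH^{|I|}(N_I(k),\Z/p^n)$. On this group $\diag(p,1)_\tau$ and the center act trivially, while $\diag(a,b)\in T_0$ acts by $\prod_Ib_\tau/a_\tau$. The twist is therefore $\delta_I$, which is trivial on $\Gamma_r$ modulo $p^n$. Since $\cJ(V)$ is $\Gamma_r$-acyclic, we obtain
\[
\varinjlim_kH^i_c(\cZ(V)/G_k,\cQ)=
\begin{cases}\cJ_r(V)\otimes Q&i=|I|,\\0&i\neq|I|,\end{cases}
\]
naturally in $V$. The Mayer--Vietoris spectral sequence of a finite affine cover of $S_J$ thus has a single row. By \eqref{MJ} it gives
\begin{equation}\label{step2}
\varinjlim_kH^{j+|I|}_c(\cZ(S_J)/G_k,\cQ)=M\otimes Q,\qquad M:=M^j_J(r,n),
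\end{equation}
independently of the cover. The Frobenius of $\cQ$ acts on $\cA(V)\otimes Q$, and hence on $M\otimes Q$, as $\Phi\otimes\sigma$.

As $M$ is finite, Lang's theorem gives $M\otimes Q=\V(M)\otimes Q$, with $\Phi\otimes\sigma$ corresponding to $1\otimes\sigma$. The sequence $0\to\Z/p^n\to Q\xrightarrow{\sigma-1}Q\to0$ is an exact sequence of free $\Z/p^n$-modules. So $\Phi\otimes\sigma-1$ is surjective on $M\otimes Q$, with kernel $\V(M)$. The long exact sequence of \eqref{AS}, together with \eqref{step1} and \eqref{step2}, now gives the isomorphism.

Each step commutes with reduction in $n$, and with pullback and trace along finite \'etale changes of level. Indeed the corresponding maps of minimal compactifications are finite, so they preserve affine covers under pullback. This gives the compatibility with $\HH$ and with change in $r$. The action of $T$ is given by \eqref{twist} and the twist by $\delta_I$.

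It remains to consider $g\in G_{\Q_p}$. It commutes with $TN$ on $\cY$ and preserves $\red$. So it acts on each $\cZ(V)\subset\cY_J/N_J$. As in Proposition \ref{strata}(3), we may compute its action on $\cA(V)\otimes Q$ on $\wt\fI_C$. The map $\iota$ is Galois equivariant except for the use of $\eps$ to define $e_1$, so that
\[
g\,\iota(z)=\iota\bigl(gz\cdot\diag(\chi(g),1)\bigr).
\]
Hence $g$ acts on $\cA(V)\otimes Q$ as $\diag(\chi(g)^{-1},1)\otimes g$. Since $g$ commutes with $N_I$, the same formula holds on $M\otimes Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Filter $\cY$ by the open sets $\bigcup_{|I|\le i}\cY_J$. The $i$-th difference is the disjoint union of the $\cY_J$ with $|I|=i$. Excision gives a spectral sequence that abuts to \eqref{hidaord}, and Theorem \ref{main} computes its first page. The first differential raises the total degree by one and lowers $i$ by one. We may therefore number this page $E_2^{j,i}$.
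\end{proof}

\subsection{Degeneration and freeness}\label{free}

The vanishing statement below is due to Grossi \cite{Gr} for the weights that she considers. We include a proof, along the same lines, because we allow all characters of $\Gamma_0$ and the prime $p=3$.

\begin{proposition}\label{vanish}
Let $\m$ be non-Eisenstein. Then $M^j_J(r,n)_\m=0$ for $j\ne|J|$. The module $M_J^{|J|}(r,n)_\m$ is free over $\Z/p^n[\Gamma_1/\Gamma_r]$, and its formation commutes with base change along the transition maps of these rings.
\end{proposition}

\begin{proof}
We first show that quasi-coherent sheaves on $S_J$ have no cohomology above degree $|J|$. For $K$ disjoint from $J$, put $S_{K,J}:=S_{K\cup J}\cap\bigcap_{\tau\in K}D_\tau$. We prove the same bound for $S_{K,J}$ by induction on $|J|$. For $J=\emptyset$ this scheme is affine. Otherwise choose $\tau\in J$. For a quasi-coherent sheaf $\mathcal G$, the sheaf $\mathcal G[1/h_\tau]$ is a pushforward along an affine map from $S_{K,J\smallsetminus\tau}$. The kernel and cokernel of $\mathcal G\to\mathcal G[1/h_\tau]$ are supported on $S_{K\cup\tau,J\smallsetminus\tau}$. The bound follows.

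Now take $r=n=1$. Let $\pi:\wt S\to S$ be a smooth toroidal compactification, with boundary $\partial$. In the normalization of $\wt S$ in $\Ig_1$, take the ideal of the reduced preimage of $D_\Sigma$, and let $\cE$ be its pushforward to $\wt S$. The eigenspaces of $\cE$ under $\Gamma_0/\Gamma_1=(\F_p^\times)^{2d}$ are reflexive of rank one, so $\cE$ is a vector bundle. With $\cE_{a,b}:=\cE(-paD_J+pbD_I)$ we have $\cL(a,b)=R\pi_*\cE_{a,b}(-\partial)$. The first paragraph gives $M_J^j(1,1)=0$ for $j>|J|$.

Suppose that $j<|J|$, and fix $b\ge b_0$. By Serre duality,
\[
\varinjlim_aH^j(\wt S,\cE_{a,b})^\vee=H^{d-j}(\pi^{-1}S_I,\ \cE_{0,b}^\vee\otimes\Omega^d).
\]
Over the ordinary locus, $\cE^\vee\otimes\Omega^d\simeq\cE(-\partial)$ by the Kodaira--Spencer isomorphism, so this sheaf has no higher direct images under $\pi$. As $d-j>|I|$, the right side vanishes. Hence $H^j(\wt S,\cE_{a,b})\to H^j(\wt S,\cE_{0,b})$ is zero for $a\gg0$. By Proposition \ref{lattice}(2), the group $M^j_J(1,1)=e_JH^j(\wt S,\cE_{0,b}(-\partial))$ comes from level $a$. It therefore maps to zero in $H^j(\wt S,\cE_{0,b})$, and so lies in the image of $H^{j-1}(\partial,\cE)$. The latter group vanishes at $\m$ by the definition of non-Eisenstein.

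For general $r$ and $n$, put $R:=\Z/p^n[\Gamma_1/\Gamma_r]$, an artinian local ring. Since $\cJ_r$ is $R$-flat, the groups $H^j(S_J,\cJ_r\otimes_RP)_\m$ form a $\delta$-functor in the finite $R$-module $P$. By Lemma \ref{local}(2), trace and reduction identify $\cJ_r\otimes_R\Z/p^{n'}[\Gamma_1/\Gamma_{r'}]$ with the sheaf attached to $(r',n')$. In particular, for $P=\F_p$ the functor vanishes outside degree $|J|$. By d\'evissage this holds for all $P$. In degree $|J|$ the functor is then exact, so it is the tensor product with its value at $R$. That value is flat and finite, hence free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{main} and Proposition \ref{vanish}, $H^i_\ord(\cY_J)_\m=0$ for $i\ne d$. The same then holds for every locally closed union of strata, so the excision and Mayer--Vietoris sequences become short exact at $\m$. Define
\[
\Fil^J:=\varprojlim_{r,n}H^d_\ord\Bigl(\bigcup_{J'\supset J}\cY_{J'}\Bigr)_\m\ \subset\ H_\m.
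\]
All the groups in this limit are finite, so the limit is exact. It follows that
\[
\gr^J=\varprojlim_{r,n}H^d_\ord(\cY_J)_\m=\varprojlim_{r,n}\V\bigl(M^{|J|}_J(r,n)_\m\bigr).
\]
The rule $t\mapsto\delta_I(t)w_Jtw_J$ is an automorphism of $\Z/p^n[\Gamma_1/\Gamma_r]$. So Proposition \ref{vanish} shows that $M_{J,\m}$ is finite and free over $\Lambda$. Since $\V(M)\otimes W=M\otimes W$ and $W$ is faithfully flat over $\Z_p$, freeness and compatibility with base change pass from $M$ to $\V(M)$. Hence $\gr^J$ is finite and free as well. The limit of the isomorphisms $\V(M)\otimes W=M\otimes W$ is the asserted one.
\end{proof}

\end{document}
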